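\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,algorithm,algorithmic,hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{fact*}{Fact}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\poly}{poly}
\newcommand{\OPT}{\mathtt{OPT}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\alg}{\textsc{Proportional Continuous Greedy}}

\title{A Short Proof of the Optimal Approximation for Submodular Maximization
under a Matroid Constraint, with Logarithmic Adaptivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper revisits the number of rounds of parallel value queries needed to
maximize a monotone submodular function over a matroid with $n$ elements and
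rank $k$. Balkanski, Rubinstein, and Singer showed that
$\cO(\log(n)\log(k/\eps^3)/\eps^3)$ rounds suffice for a $1-1/e-\cO(\eps)$
approximation with high probability.

We give a short proof of their theorem, which also lowers the number of rounds
to $\cO(\log(n/\eps)/\eps)$. The algorithm is a single loop: continuous greedy,
with each direction chosen as a proportionally fair point of the matroid
polytope. The analysis applies $r\ge 1+\ln r$ to the fairness condition and
telescopes the logarithms. It needs no thresholds, no discarding of elements,
and no exchange argument outside the standard final rounding.
\end{abstract}

\section{Introduction}

This paper concerns the adaptive complexity of maximizing a monotone submodular
function over a matroid. In the model of Balkanski and Singer~\cite{BS18}, an
algorithm submits its value queries in batches of polynomial size, and its
\emph{adaptivity} is the number of batches. They proved that a constant factor
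approximation requires $\Omega(\log n/\log\log n)$ rounds, already under a
cardinality constraint. For that constraint and any fixed $\eps>0$,
$\cO(\log n)$ rounds give a $1-1/e-\eps$ approximation~\cite{BRS19a,EN19}.

\subsection{Adaptivity under a matroid constraint}

For a general matroid, continuous greedy achieves the ratio
$1-1/e$~\cite{CCPV11}, and polynomially many queries cannot do
better~\cite{NW78}. Its usual implementation takes polynomially many steps.
Balkanski, Rubinstein, and Singer~\cite{BRS19} obtained $1-1/e-\cO(\eps)$, with
probability $1-o(1)$, in $\cO(\log(n)\log(k/\eps^3)/\eps^3)$ rounds. In
independent work, Chekuri and Quanrud~\cite{CQ19} and Ene, Nguyen, and
Vladu~\cite{ENV19} used $\cO(\log^2(n)/\eps^3)$ rounds. These are the only
earlier proofs we know of. Each runs a parallel version of threshold greedy
inside every step of continuous greedy, and that subroutine accounts for most of
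the analysis.

\begin{center}
\emph{Can continuous greedy finish in logarithmically many steps\\
while spending a single round on each step?}
\end{center}

\subsection{Main result}

We show that it can, after a change in the rule that selects the direction.

\begin{theorem*}
For every $\eps\in(0,1/4]$, a polynomial-time algorithm with adaptivity
$\lceil \ln(n/\eps)/\eps\rceil+1$ finds, with probability at least $1-1/n$, a
$1-1/e-5\eps$ approximation to the maximum of a monotone submodular function
over a matroid.
\end{theorem*}

For $n\ge2$ and $k\ge1$ we have $\log(n/\eps)=\cO(\log(n)\log(k/\eps^3))$, so
this contains the main theorem of~\cite{BRS19}. For fixed $\eps$ it removes the
factor $\log k$ and meets the lower bound of~\cite{BS18} up to a factor
$\cO(\log\log n)$. We are not aware of an earlier $\cO(\log n)$ bound for general
matroids. As in the main theorem of~\cite{BRS19}, rounds count queries to the
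function. Queries to the matroid are made sequentially.

\subsection{Technical overview}

The algorithm takes $T$ steps of length $1/T$. After moving in a direction
$x^t$, it measures the marginal contributions $v^t$ at the point where it has
arrived. By submodularity, the step gained value at rate at least
$\sum_a x^t_av^t_a$. We treat the term $x^t_av^t_a$ as the \emph{budget} of
element $a$, and let the next direction $x^{t+1}$ maximize the budget-weighted
sum of the logarithms of its coordinates. Up to an $\cO(\eps)$ loss, first-order
optimality says that an optimal set $O$ satisfies
\[
\sum_{a} x^t_av^t_a\ \ge\ \sum_{a\in O}v^t_a\,\frac{x^t_a}{x^{t+1}_a}.
\]
Without the ratios $x^t_a/x^{t+1}_a$, this is the inequality behind the usual
analysis of continuous greedy. A ratio is below $1$ only when the coordinate
grows, and the loss is then at most the increase of $\ln x_a$. We keep all
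coordinates in $[\eps/n,1]$, so the net increase over the whole run is at most
$\ln(n/\eps)$. Spread over $T\approx\ln(n/\eps)/\eps$ steps, this costs
$\cO(\eps)$. Section~\ref{sec:fair} constructs the directions, and
Section~\ref{sec:main} carries out the calculation.

\subsection{Previous techniques and sources of ideas}

The algorithm of~\cite{BRS19} has three nested loops: continuous greedy steps,
decreasing thresholds, and rounds that add a prefix of a random feasible sequence
and discard elements. Its analysis needs an invariant for the threshold, a bound
on the value of the random prefix, an exchange ordering of the optimum, and
concentration across the steps. The algorithm of~\cite{CQ19} has the same three
levels, with independent sampling and pruning in place of random sequences.

The closest earlier work is~\cite{ENV19}. It changes coordinates
multiplicatively from a small uniform start, and it evaluates the gradient at a
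point beyond the step so that the gain is never overestimated. We use both ideas.
That algorithm also uses epochs, a guess of the optimal value, and buckets of
gradient values. It is analyzed through tight sets and a fractional exchange
lemma that maintains an evolving optimal solution. Here one optimality condition
replaces this machinery, and the number of rounds is fixed in advance.

The update rule has a long history in concave optimization. Proportional fairness,
with budgets equal to allocation times marginal utility, comes from Kelly's work
on rate control~\cite{K97}. On the simplex, and without the lower bound on
coordinates, the update is the multiplicative gradient method used by
Cover~\cite{C84}. Rates of order $\log(n)/T$ are known for that
method~\cite{Z21} and for the related proportional response
dynamics~\cite{BDX11}. Keeping weights away from zero to control a logarithmic
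potential is a device of Herbster and Warmuth~\cite{HW98}. Our contribution is to
use this update for the directions of continuous greedy and to analyze the
combination.

\subsection{Preliminaries}

\paragraph{Submodularity.} Let $N=[n]$, let $f:2^N\to\mathbb{R}_{\ge0}$, and write
$f_S(a)=f(S\cup\{a\})-f(S)$. We assume that $f$ is monotone and submodular, that
is,
\begin{equation}\label{eq:sub}
f_S(a)\ \ge\ f_{S'}(a)\ \ge\ 0\qquad\text{for all } S\subseteq S'\subseteq N
\text{ and } a\in N .
\end{equation}

\paragraph{Adaptivity.} An algorithm is $r$-adaptive if its queries to $f$ fall
into $r$ rounds of polynomial size, with each query depending only on the answers
from earlier rounds. Throughout, $\eps\in(0,1/4]$, and polynomial means
polynomial in $n$ and $1/\eps$.

\paragraph{Matroids.} Let $\M\subseteq2^N$ be the family of independent sets of a
matroid, given by an independence oracle. Let $P(\M)$ be the convex hull of the
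vectors $\ones_I$ for $I\in\M$. After deleting elements that lie in no independent
set, we may assume that all singletons are independent. Fix a set $O\in\M$ of
maximum value $\OPT=f(O)$.

\paragraph{The multilinear extension.} For $y\in[0,1]^n$, the random set $R\sim y$
includes each $a$ independently with probability $y_a$. Put
\[
F(y)=\E_{R\sim y}[f(R)],\qquad g_a(y)=\E_{R\sim y}[f_R(a)].
\]
If $y\le y'$ coordinatewise, then $R\sim y$ and $R'\sim y'$ can be coupled so that
$R\subseteq R'$. Like~\cite{BRS19}, we finish with a standard rounding theorem.

\begin{fact*}[Swap rounding~\cite{CVZ10}]
There is a randomized polynomial-time procedure that, given $y\in P(\M)$ and
making no query to $f$, returns $S\in\M$ with $\E[f(S)]\ge F(y)$.
\end{fact*}

\section{Fair Directions}\label{sec:fair}

In this section we construct the directions in which the algorithm moves. They
are taken from the compact convex set
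\[
Q=\{x\in P(\M): x_a\ge\eps/n\ \text{ for all }a\in N\}.
\]
This set contains $u=(1/n,\dots,1/n)$, the average of the singletons. It also
contains $(1-\eps)\ones_I+\eps u$ for every $I\in\M$.

\begin{definition}
A point $x\in Q$ is \textbf{fair} for the budgets $b\in\mathbb{R}^n_{\ge0}$ if
\begin{equation}\label{eq:fair}
\sum_{a\in N}b_a\ \ge\ (1-2\eps)\sum_{a\in I}\frac{b_a}{x_a}
\qquad\text{for all } I\in\M .
\end{equation}
\end{definition}

\begin{lemma}\label{lem:fair}
For every $b\in\mathbb{R}^n_{\ge0}$ there is a fair point.
\end{lemma}
\begin{proof}
Let $x$ maximize $W(x)=\sum_a b_a\ln x_a$ over $Q$. For $I\in\M$, the derivative
of $W$ at $x$ toward $z=(1-\eps)\ones_I+\eps u\in Q$ is
$\sum_a b_a(z_a/x_a-1)$, and it is not positive. Hence
$\sum_a b_a\ge\sum_a b_az_a/x_a\ge(1-\eps)\sum_{a\in I}b_a/x_a$.
\end{proof}

Once $b$ is known, finding a fair point takes no query to $f$ and therefore no
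adaptive round. It can also be done in polynomial time, by repeatedly moving
toward a set that violates~\eqref{eq:fair}. See Appendix~\ref{app:fair}.

\section{The Proportional Continuous Greedy Algorithm}\label{sec:main}

We now state the algorithm, bound its adaptivity, and prove its approximation
guarantee.

\subsection{The algorithm}

The algorithm maintains a position $y^t$ and a direction $x^t$. Call a vector $v$
\emph{accurate at} $y$ if
\begin{equation}\label{eq:acc}
g_a(y)\ \le\ v_a\ \le\ g_a(y)+\eps\,\OPT/n\qquad\text{for all }a\in N.
\end{equation}

\begin{algorithm}[H]
\caption{\alg}
\begin{algorithmic}
\STATE $T\leftarrow\lceil\ln(n/\eps)/\eps\rceil$, \quad
       $y^0\leftarrow\mathbf{0}$, \quad $x^1\leftarrow u$
\FOR{$t=1$ to $T$}
\STATE $y^t\leftarrow y^{t-1}+x^t/T$
\STATE $v^t\leftarrow$ an estimate of $g(y^t)$, from one round of queries
\STATE $x^{t+1}\leftarrow$ a fair point for the budgets $b_a=x^t_av^t_a$
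\ENDFOR
\RETURN $y^T$
\end{algorithmic}
\end{algorithm}

Every $y^t$ lies in $[0,1]^n$. The output is the average of $x^1,\dots,x^T$, so it
lies in $P(\M)$.

\subsection{Adaptivity}

Only the estimates use $f$. The next lemma is a direct application of Hoeffding's
inequality and is proved in Appendix~\ref{app:main}.

\begin{lemma}\label{lem:sample}
For $\delta\in(0,1)$, \alg\ can be run in $T$ rounds of
$\poly(n,1/\eps,\log(1/\delta))$ queries so that, with probability at least
$1-\delta/2$, every $v^t$ is accurate at $y^t$.
\end{lemma}

\subsection{Approximation guarantee}

For Lemmas~\ref{lem:gain} to~\ref{lem:value}, fix a run in which all estimates are
accurate. The argument is then deterministic. We first bound the gain of a step by
the marginal contributions at its end.

\begin{lemma}\label{lem:gain}
For $1\le t\le T$, we have
$T\big(F(y^t)-F(y^{t-1})\big)\ge\sum_{a\in N}x^t_av^t_a-\eps\,\OPT$.
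\end{lemma}
\begin{proof}
Move from $y^{t-1}$ to $y^t$ one coordinate at a time. At any point $y\le y^t$ on
the way, the slope of $F$ in coordinate $a$ is
$\E_{R\sim y}[f_{R\setminus\{a\}}(a)]$. By coupling and~\eqref{eq:sub}, this is at
least $g_a(y^t)\ge v^t_a-\eps\,\OPT/n$. Coordinate $a$ increases by $x^t_a/T$, and
$\sum_a x^t_a\le n$.
\end{proof}

Next we divide the value that $O$ would add among its elements. Write
$O=\{o_1,\dots,o_\ell\}$ and, for $0\le t\le T$, define
\[
w^t_{o_j}=\E_{R\sim y^t}\big[f_{R\cup\{o_1,\dots,o_{j-1}\}}(o_j)\big]\ \ge\ 0.
\]
By coupling and~\eqref{eq:sub}, for $a\in O$ and $t\ge1$,
\begin{equation}\label{eq:w1}
w^t_a\le g_a(y^t)\le v^t_a\qquad\text{and}\qquad w^t_a\le w^{t-1}_a .
\end{equation}
These shares sum to $\E_{R\sim y^t}[f(R\cup O)-f(R)]$. Since
$f(O)\le f(R\cup O)\le f(R)+f(O)$,
\begin{equation}\label{eq:w2}
\OPT-F(y^t)\ \le\ \sum_{a\in O}w^t_a\ \le\ \OPT .
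\end{equation}
For $0\le t\le T$, define the potential
\[
\Phi_t=\frac{1-2\eps}{T}\sum_{a\in O}w^t_a\ln\frac{1}{x^{t+1}_a}.
\]
Each logarithm lies between $0$ and $\ln(n/\eps)\le\eps T$, so~\eqref{eq:w2} gives
\begin{equation}\label{eq:phi}
0\ \le\ \Phi_t\ \le\ \eps\,\OPT .
\end{equation}
The central step is that the usual continuous greedy inequality holds up to the
change in this small potential.

\begin{lemma}\label{lem:step}
For $1\le t\le T$,
\[
T\big(F(y^t)-F(y^{t-1})\big)\ \ge\ (1-3\eps)\OPT-F(y^t)+T(\Phi_t-\Phi_{t-1}).
\]
\end{lemma}
\begin{proof}
We have
\begin{align*}
\sum_{a\in N}x^t_av^t_a
&\ \ge\ (1-2\eps)\sum_{a\in O}w^t_a\,\frac{x^t_a}{x^{t+1}_a}
&&\text{by \eqref{eq:fair} with $I=O$, and $v^t_a\ge w^t_a$}\\
&\ \ge\ (1-2\eps)\sum_{a\in O}w^t_a
   \Big(1+\ln\frac1{x^{t+1}_a}-\ln\frac1{x^t_a}\Big)
&&\text{since $r\ge1+\ln r$}\\
&\ \ge\ (1-2\eps)\sum_{a\in O}w^t_a+T(\Phi_t-\Phi_{t-1})
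&&\text{since $w^t_a\le w^{t-1}_a$ and $x^t_a\le1$}\\
&\ \ge\ \OPT-F(y^t)-2\eps\,\OPT+T(\Phi_t-\Phi_{t-1})
&&\text{by both bounds in \eqref{eq:w2}.}
\end{align*}
Now apply Lemma~\ref{lem:gain}.
\end{proof}

It remains to solve this recurrence.

\begin{lemma}\label{lem:value}
The output satisfies $F(y^T)\ge(1-1/e-4\eps)\OPT$.
\end{lemma}
\begin{proof}
Let $D_t=(1-4\eps)\OPT-F(y^t)+\Phi_t$. By Lemma~\ref{lem:step} and~\eqref{eq:phi},
\[
T(D_{t-1}-D_t)\ \ge\ (1-3\eps)\OPT-F(y^t)\ \ge\ D_t ,
\]
so $D_t\le D_{t-1}/(1+1/T)$. Also $D_0\le(1-3\eps)\OPT$. Since
$(1+1/T)^{T+1}\ge e$ and $1/T\le\eps$,
\[
D_T\ \le\ (1+1/T)^{-T}(1-3\eps)\OPT\ \le\ \frac{(1+\eps)(1-3\eps)}{e}\,\OPT
\ \le\ \frac{\OPT}{e}.
\]
The claim follows because $\Phi_T\ge0$.
\end{proof}

To obtain a set, we round $y^T$ several times and keep the best outcome. The
following consequence of Markov's inequality is proved in
Appendix~\ref{app:main}.

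\begin{lemma}\label{lem:round}
Let $y\in P(\M)$. With probability at least $1-\delta/2$, the best of
$\lceil(2/\eps)\ln(2/\delta)\rceil$ independent swap roundings of $y$ has value at
least $F(y)-\eps\,\OPT$.
\end{lemma}

The theorem in the introduction is the case $\delta=1/n$ of the following.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1/4]$ and $\delta\in(0,1)$, there is a
$(\lceil\ln(n/\eps)/\eps\rceil+1)$-adaptive algorithm that, given a monotone
submodular $f$ and a matroid $\M$, returns $S\in\M$ such that
$f(S)\ge(1-1/e-5\eps)\OPT$ with probability at least $1-\delta$. It uses
$\poly(n,1/\eps,\log(1/\delta))$ oracle queries and arithmetic operations.
\end{theorem}
\begin{proof}
Run \alg\ in $T$ rounds. By Lemmas~\ref{lem:sample} and~\ref{lem:value},
$F(y^T)\ge(1-1/e-4\eps)\OPT$ except with probability $\delta/2$. Evaluate the
roundings of Lemma~\ref{lem:round} in one more round and return the best. This
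loses at most $\eps\,\OPT$, except with probability $\delta/2$. The fair points
are computed in polynomial time by Lemma~\ref{lem:compute} below.
\end{proof}

\begin{thebibliography}{CCPV11}
\small

\bibitem[BDX11]{BDX11} B.~Birnbaum, N.~Devanur, and L.~Xiao. Distributed
algorithms via gradient descent for Fisher markets. \emph{EC}, 2011.

\bibitem[BRS19a]{BRS19a} E.~Balkanski, A.~Rubinstein, and Y.~Singer. An
exponential speedup in parallel running time for submodular maximization without
loss in approximation. \emph{SODA}, 2019.

\bibitem[BRS19b]{BRS19} E.~Balkanski, A.~Rubinstein, and Y.~Singer. An optimal
approximation for submodular maximization under a matroid constraint in the
adaptive complexity model. \emph{STOC}, 2019. arXiv:1811.03093.

\bibitem[BS18]{BS18} E.~Balkanski and Y.~Singer. The adaptive complexity of
maximizing a submodular function. \emph{STOC}, 2018.

\bibitem[CCPV11]{CCPV11} G.~Calinescu, C.~Chekuri, M.~P\'al, and J.~Vondr\'ak.
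Maximizing a monotone submodular function subject to a matroid constraint.
\emph{SIAM J. Comput.}, 40(6), 2011.

\bibitem[Cov84]{C84} T.~Cover. An algorithm for maximizing expected log
investment return. \emph{IEEE Trans. Inform. Theory}, 30(2), 1984.

\bibitem[CQ19]{CQ19} C.~Chekuri and K.~Quanrud. Parallelizing greedy for
submodular set function maximization in matroids and beyond. \emph{STOC}, 2019.
arXiv:1811.12568.

\bibitem[CVZ10]{CVZ10} C.~Chekuri, J.~Vondr\'ak, and R.~Zenklusen. Dependent
randomized rounding via exchange properties of combinatorial structures.
\emph{FOCS}, 2010. See Theorem~1.4 and Section~3 of the preprint
arXiv:0909.4348.

\bibitem[EN19]{EN19} A.~Ene and H.~L.~Nguyen. Submodular maximization with
nearly-optimal approximation and adaptivity in nearly-linear time. \emph{SODA},
2019.

\bibitem[ENV19]{ENV19} A.~Ene, H.~L.~Nguyen, and A.~Vladu. Submodular
maximization with matroid and packing constraints in parallel. \emph{STOC}, 2019.
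arXiv:1808.09987.

\bibitem[FW56]{FW56} M.~Frank and P.~Wolfe. An algorithm for quadratic
programming. \emph{Naval Res. Logist. Quart.}, 3, 1956.

\bibitem[HW98]{HW98} M.~Herbster and M.~Warmuth. Tracking the best expert.
\emph{Machine Learning}, 32, 1998.

\bibitem[Kel97]{K97} F.~Kelly. Charging and rate control for elastic traffic.
\emph{European Trans. Telecommunications}, 8(1), 1997.

\bibitem[NW78]{NW78} G.~Nemhauser and L.~Wolsey. Best algorithms for
approximating the maximum of a submodular set function. \emph{Math. Oper. Res.},
3(3), 1978.

\bibitem[Zha21]{Z21} R.~Zhao. Convergence rate analysis of the multiplicative
gradient method for PET-type problems. arXiv:2109.05601, 2021.

\end{thebibliography}

\appendix
\section*{Appendix}

\section{Discussion of Extensions and Scope}

\paragraph{Other constraints.} The matroid structure is used only to maximize
linear functions in Lemma~\ref{lem:compute} and to round. Lemma~\ref{lem:value}
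therefore holds, with the same proof, for any family $\M$ that contains all
singletons. The fractional solution is found in polynomial time whenever
nonnegative linear functions can be maximized over $\M$ in polynomial time.

\paragraph{Matroid queries.} Beyond their adaptivity bounds, \cite{BRS19}
and~\cite{CQ19} also bound the number of parallel steps of matroid queries. We
make no claim about that separate measure, and we have not tried to minimize the
total number of queries.

\section{Deferred Proof from Section~\ref{sec:fair}}\label{app:fair}

The proof of Lemma~\ref{lem:fair} becomes an algorithm by the method of Frank and
Wolfe~\cite{FW56}.

\begin{lemma}\label{lem:compute}
A fair point for $b$ can be found with at most $1+4n^2\eps^{-4}\ln n$ runs of the
greedy algorithm for a maximum-weight independent set.
\end{lemma}
\begin{proof}
If $b=\mathbf{0}$, return $u$. Otherwise scale $b$ so that $\sum_ab_a=1$, and
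start from $x=u$. Use the greedy algorithm to find $I\in\M$ maximizing
$\sum_{a\in I}b_a/x_a$. If this $I$ satisfies~\eqref{eq:fair}, then $x$ is fair.
If not, replace $x$ by $(1-\gamma)x+\gamma z\in Q$ and repeat, where
$z=(1-\eps)\ones_I+\eps u$ and $\gamma=\eps^3/(2n^2)$.

Consider one update and put $r_a=z_a/x_a-1\in[-1,n/\eps]$. Since $I$
violates~\eqref{eq:fair}, we have $\sum_ab_ar_a>\frac{1-\eps}{1-2\eps}-1\ge\eps$.
As $\ln(1+s)\ge s-s^2$ for $s\ge-1/2$, the update increases
$W(x)=\sum_ab_a\ln x_a$ by
\[
\sum_ab_a\ln(1+\gamma r_a)\ \ge\ \gamma\eps-\frac{\gamma^2n^2}{\eps^2}
\ =\ \frac{\eps^4}{4n^2}.
\]
Since $W(u)=-\ln n$ and $W\le0$ on $Q$, there are at most $4n^2\eps^{-4}\ln n$
updates.
\end{proof}

\section{Deferred Proofs from Section~\ref{sec:main}}\label{app:main}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Add the empty set and all singletons to the first round of queries, and let
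$\mu=\max_af_\emptyset(a)\le\OPT$. Every marginal contribution lies in $[0,\mu]$.
If $\mu=0$, then $v^t=\mathbf{0}$ is accurate, so assume $\mu>0$.

In iteration $t$, draw $m=\lceil2n^2\eps^{-2}\ln(4nT/\delta)\rceil$ fresh
independent sets $R_1,\dots,R_m\sim y^t$. Query all sets $R_i$ and $R_i\cup\{a\}$
in one round, and put
\[
v^t_a=\frac1m\sum_{i=1}^mf_{R_i}(a)+\frac{\eps\mu}{2n}\ \ge\ 0.
\]
Condition on the earlier rounds. By Hoeffding's inequality, the sample mean differs
from $g_a(y^t)$ by more than $\eps\mu/(2n)$ with probability at most
$2\exp(-m\eps^2/(2n^2))\le\delta/(2nT)$. Outside this event, $v^t_a$
satisfies~\eqref{eq:acc}. A union bound over $a$ and $t$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
We may assume $\OPT>0$. For one rounding $S$, the variable $\OPT-f(S)$ is
nonnegative and has mean at most $G=\OPT-F(y)\le\OPT$. By Markov's inequality,
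\[
\Pr\big[f(S)<F(y)-\eps\,\OPT\big]\ \le\ \frac{G}{G+\eps\,\OPT}
\ \le\ \frac1{1+\eps}\ \le\ e^{-\eps/2}.
\]
Hence all $\lceil(2/\eps)\ln(2/\delta)\rceil$ roundings fail with probability at
most $\delta/2$.
\end{proof}

\end{document}
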